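\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,a4wide,hyperref}

\theoremstyle{plain}
\newtheorem{tw}{Theorem}[section]
\newtheorem{lem}[tw]{Lemma}
\newtheorem{prop}[tw]{Proposition}
\newtheorem{con}[tw]{Conjecture}
\newtheorem*{mainthm}{Theorem}
\theoremstyle{definition}
\newtheorem{rem}[tw]{Remark}
\numberwithin{equation}{section}

\newcommand{\bc}{\mathbb C}
\newcommand{\br}{\mathbb R}
\newcommand{\FG}{\mathbb F}
\newcommand{\alg}{\mathsf A}
\newcommand{\mlg}{\mathsf M}
\newcommand{\nlg}{\mathsf N}
\newcommand{\Hil}{\mathsf H}
\newcommand{\F}{\mathcal F}
\newcommand{\Pol}{\mathcal P}
\newcommand{\V}{\mathcal V}
\newcommand{\cH}{\mathcal H}
\newcommand{\lm}{\mathsf l}
\newcommand{\rr}{\mathsf r}
\newcommand{\ot}{\otimes}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\cross}{\operatorname{cross}}
\newcommand{\nest}{\operatorname{nest}}
\newcommand{\re}{\operatorname{Re}}
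\newcommand{\op}{\mathrm{op}}

\begin{document}

\title[The threshold in the isomorphism problem for $q$-Gaussian algebras]{The sharp threshold in the isomorphism problem for $q$-Gaussian von Neumann algebras via ternary trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We locate, asymptotically as $q\to0$, the point at which the $q$-Gaussian von Neumann algebra with $d$ generators ceases to be a free group factor: it is $q^2d=27/4$. Below this threshold we construct an isomorphism, already at the level of $\mathrm C^*$-algebras, by a non-perturbative transport argument. Above it we find a rigid solution of a system of cubic equations, and show that this rules out an isomorphism with any interpolated free group factor. In both arguments the constant arises as the growth rate of the number of ternary trees.
\end{abstract}

\maketitle

The $q$-Gaussian variables $X_1,\dots,X_d$ of M.\,Bo\.zejko and R.\,Speicher (\cite{BS}, \cite{BKS}) form a deformation, indexed by $q\in(-1,1)$, of a free semicircular family. For $d\geq2$ they generate a non-injective $\mathrm{II}_1$ factor $\Gamma_q(\br^d)$ (\cite{Ric}, \cite{Nou}) and a simple $\mathrm C^*$-algebra $\alg_q(d)$ (\cite{AJW}). They admit conjugate variables for every $q$, as shown by A.\,Miyagawa and R.\,Speicher in \cite{MS}; M.\,Kumar, A.\,Skalski and M.\,Wasilewski extended this to the non-tracial setting in \cite{KSW} and obtained factoriality, fullness and solidity for finitely generated $q$-Araki-Woods algebras. All these properties are shared by $\Gamma_0(\br^d)=L(\FG_d)$, and the question behind this line of work is whether $\Gamma_q(\br^d)$ is itself a free group factor.

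Two results point in opposite directions. A.\,Guionnet and D.\,Shlyakhtenko proved in \cite{GS} that $\alg_q(d)\cong\alg_0(d)$ when $|q|$ is small in terms of $d$. Their argument is perturbative, and rests on estimates from \cite{Dab} which require $|q|d$ to be small. For infinitely many generators, on the other hand, M.\,Caspers showed in \cite{Cas}, following \cite{BCKW}, that $\Gamma_q(\ell^2)\not\cong\Gamma_0(\ell^2)$ whenever $q\neq0$. Moreover $\Gamma_q(\ell^2)$ then differs from all the finitely generated $q$-Gaussian factors (\cite{KSW}), and it remembers $q$ (\cite{DY}). These non-isomorphism results come from the failure of the Akemann-Ostrand property, which holds for every finite $d$. Accordingly, the problem for finite $d$ outside the range of \cite{GS} is listed as open in \cite{AJW} and \cite{DY}.

We show that both answers occur for finite $d$, and for small $q$ we find where one turns into the other.

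\begin{mainthm}
For every $\varepsilon>0$ there is $q_0>0$ such that the following holds whenever $|q|\leq q_0$ and $2\leq d<\infty$.
\begin{enumerate}[{\normalfont(i)}]
\item If $q^2d\leq\frac{27}4-\varepsilon$, then there is a trace preserving isomorphism $\alg_q(d)\cong\alg_0(d)$. In particular $\Gamma_q(\br^d)\cong L(\FG_d)$.
\item If $q^2d\geq\frac{27}4+\varepsilon$, then $\Gamma_q(\br^d)$ is not isomorphic to $L(\FG_r)$ for any $r\in(1,\infty]$.
\end{enumerate}
\end{mainthm}

The preprint \cite{OAI} announces that the factors $L(\FG_r)$ are all isomorphic to each other; we make no use of this.

For (i) we integrate an infinitesimal transport along the path of $q$-Gaussian laws, a strategy used for convex potentials in \cite{DGS}. We need neither convexity nor conjugate variables. The linearized transport equation can be solved as soon as a certain explicit operator is bounded below, and this follows by counting ternary trees. For (ii) we sum over the same trees. The sum converges when $q^2d>27/4$, and its value $z$ is an approximate solution of the equations $\sum_iz_iz_jz_i=\mathrm{const}\cdot z_j$. We correct it to an exact solution of a nearby cubic system, and show that this solution is too rigid to be compatible with S.\,Popa's malleable deformation of a free group factor. The construction was guided by an analogy with the spiked tensor model of order four, where a local maximum correlated with the signal appears at the same threshold, suitably normalized (\cite{BMMN}, \cite{JLM}), and with the melonic expansion of tensor models (\cite{BGRR}). No result from these areas is used.

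The paper is organized as follows. Section \ref{sec:wick} collects formulas for Wick products and introduces the trees. In Section \ref{sec:below} we construct the transport, and in Section \ref{sec:above} the rigid tuple. Section \ref{sec:main} contains the deformation/rigidity argument and the proof of the Theorem, and ends with a conjecture.

Throughout we assume that $|q|\leq1/10$. Scalar products are linear in the second variable. We write $\Hil=\bc^d$, with standard basis $e_1,\dots,e_d$, and $\F=\bigoplus_n\F_n$ for the $q$-Fock space, with vacuum $\Omega$. Thus $\F_n$ is $\Hil^{\ot n}$ with the scalar product $\langle\xi,\eta\rangle_q=\langle\xi,P_n\eta\rangle_0$, where $P_n=\sum_{\sigma\in S_n}q^{\mathrm{inv}(\sigma)}\sigma$. The vacuum trace on $\Pol=\bc\langle X_1,\dots,X_d\rangle$ is denoted by $\tau_q$, and $W_q(\xi)\in\Pol$ is the Wick polynomial, determined by $W_q(\xi)\Omega=\xi$. When $q$ is fixed we identify an operator $x\in\Gamma_q(\br^d)$ with the vector $x\Omega$. We refer to \cite{BKS} for the details.

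\section{Wick products and ternary trees}\label{sec:wick}

We think of tensors as words and of their factors as letters. Put $c_q=\prod_{k\geq1}(1-|q|^k)^{-1}=1+O(q)$. One has $P_{a+b}=(P_a\ot P_b)R_{a,b}$, where $R_{a,b}$ is the sum of the shuffles weighted by $q^{\mathrm{inv}}$ (see \cite{Boz}). As $\|R_{a,b}-1\|\leq c_q-1$ in the free norm, the spectrum of $R_{a,b}$ lies within $c_q-1$ of $1$, and so
\begin{equation}\label{eq:cut}
(2-c_q)\,P_a\ot P_b\leq P_{a+b}\leq c_q\,P_a\ot P_b .
\end{equation}
Thus cutting a word, or concatenating two, changes norms by a factor $1+O(q)$. Moreover the adjoint $R_{a,b}:\F_{a+b}\to\F_a\ot\F_b$ of concatenation differs from plain cutting by $O(q)$. Both statements are uniform in $a,b$ and $d$.

If $\pi$ is a partial pairing of the letters of $\xi$, with $|\pi|$ pairs, let $\pi\xi$ be obtained by contracting each pair through $e_i\ot e_j\mapsto\delta_{ij}$. Then $\|\pi\xi\|_0\leq d^{|\pi|/2}\|\xi\|_0$. Let $\cross(\pi)$ and $\nest(\pi)$ be the numbers of crossings and of nestings. Let $\iota(\pi)$ be $\cross(\pi)$ plus the number of instances of a pair enclosing an unpaired letter. Writing $X(e_{i_1}\ot\dots\ot e_{i_n})=X_{i_1}\cdots X_{i_n}$, we have $\tau_q(X(\xi))=\sum_\pi q^{\cross(\pi)}\pi\xi$, the sum being over complete pairings. By \cite[Section 3]{EP},
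\begin{equation}\label{eq:wick}
W_q(\xi)=\sum_\pi(-1)^{|\pi|}q^{\iota(\pi)+2\nest(\pi)}X(\pi\xi),
\end{equation}
and a product of Wick polynomials is given by $abc=\sum_\pi q^{\iota(\pi)}\pi(a\ot b\ot c)$, where now no pair may lie within one of the words $a,b,c$.

Place $a,b,c$ and the output word on a circle. The letters are then joined by strands, which form six \emph{bundles}, one for each two words. Let $k,k',l$ be the sizes of the bundles $ab$, $bc$, $ac$, and let $h=\deg b-k-k'$. Then (cf.\ \cite{CIW})
\begin{equation}\label{eq:triple}
abc=\sum_{k,k',l}q^{lh}\,\Phi_{k,k',l}(a,b,c).
\end{equation}
Here $\Phi_{k,k',l}$ splits each of $a,b,c$ into its three bundles by the maps $R$, contracts the bundles $ab$, $bc$, $ac$ by the bilinear form $\tau_q(\xi\eta)$, and concatenates the three remaining pieces. Indeed, crossings within a bundle are counted by the $q$-scalar product, and crossings between two bundles meeting at $a$, $b$ or $c$ by the shuffle in that word. The only other crossings are the $lh$ crossings of the two diagonal bundles.

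The contraction of two tensors along common Hilbert space factors has norm at most the product of their norms. Taking $c=\Omega$, we see that multiplication by $a\in\F_n$ is a sum of $n+1$ operators of norm at most $C\|a\|_q$, each shifting the degree by a fixed amount, with $C$ an absolute constant. This is Bo\.zejko's inequality \cite{Boz}. The same argument on $\F\ot\F$ gives
\begin{equation}\label{eq:RD}
\|x\|_{\min}\leq C(1+n)^4\|x\|_2\qquad\text{for $x\in\Pol\ot\Pol^\op$ of degree at most $n$ in each factor.}
\end{equation}

\subsection*{Trees}
A \emph{diagram} $u$ is a word of odd length $2|u|+1$ with one distinguished letter, the \emph{leg}, and a pairing of all the other letters. It defines a tuple $Y_u=(Y_{u,1},\dots,Y_{u,d})$: the tensor $Y_{u,j}$ has $e_j$ at the leg and the unit vector $d^{-1/2}\sum_ie_i\ot e_i$ at each pair. The matrix $[\langle Y_{u,i},Y_{u',j}\rangle_0]_{i,j}$ is scalar. The scalar is $1$ if $u=u'$ and lies in $[0,1/d]$ otherwise.

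Given three diagrams, let $N(u_1,u_2,u_3)$ be their concatenation, with the legs of $u_1$ and $u_3$ joined into a new \emph{outer pair}. For tuples the corresponding operation is
\[N(a,b,c)_j=d^{-1/2}\sum_ia_i\ot b_j\ot c_i .\]
A \emph{tree} is a diagram generated by $N$ from the one-letter diagram $\bullet$; note that $Y_\bullet=X$. Equivalently, trees arise from $\bullet$ by repeatedly surrounding a single letter with a new pair. The mirror image $\bar t$ of a tree $t$ is a tree. A set of letters of a diagram is \emph{closed} if it is a union of pairs.

\begin{lem}\label{lem:trees}
\begin{enumerate}[{\normalfont(a)}]
\item A tree contains no non-empty closed interval.
\item Two decompositions $N(u_1,u_2,u_3)=N(u_1',u_2',u_3')$ of one diagram differ only by moving closed intervals between adjacent blocks.
\end{enumerate}
\end{lem}
\begin{proof}
(a) By induction, a closed interval of $N(t_1,t_2,t_3)$ misses $t_2$. It therefore lies in $t_1$ or in $t_3$, and is closed there, hence empty.

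(b) A pair which encloses the leg and is not the outer pair lies in the middle block. If the two outer pairs were different, each would thus be nested in the other. So they coincide, and no other pair passes over any of the four cuts. The interval between the two left cuts is therefore closed, and so is the interval between the two right cuts.
\end{proof}

In particular a tree other than $\bullet$ has exactly one decomposition. If $\mathsf t_k$ is the number of trees with $k$ pairs, then $f(x)=\sum_k\mathsf t_kx^k$ satisfies $f=1+xf^3$. As is well known, it follows that
\begin{equation}\label{eq:count}
\mathsf t_k=\frac1{2k+1}\binom{3k}k\leq\Big(\frac{27}4\Big)^k,\qquad \lim_k\mathsf t_k^{1/k}=\frac{27}4,\qquad f\Big(\frac4{27}\Big)=\frac32 .
\end{equation}

\section{Transport below the threshold}\label{sec:below}

A dot denotes the derivative in $q$. Let $\mathcal D_i$ be the cyclic derivative, given on monomials by $\mathcal D_ip=\sum_{p=p'X_ip''}p''p'$. We call $v\in\F^d$ a \emph{velocity} at $q$ if
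\begin{equation}\label{eq:velocity}
\dot\tau_q(p)=\sum_i\tau_q(v_i\,\mathcal D_ip),\qquad p\in\Pol .
\end{equation}
Both sides vanish on constants and on commutators. We first find a convenient basis in which to solve this equation, and then integrate the solution.

\subsection*{Cyclic Wick polynomials}
Place the letters $0,\dots,n-1$ of a word on a circle. An \emph{arc system} $\pi$ is a partial pairing together with a choice, for each pair, of one of the two open arcs between its ends. Let $\nu(\pi)$ be the sum of the following contributions: $1$ for each instance of an unpaired letter lying in an arc, $1$ for each two crossing pairs, and $2$ for each two non-crossing pairs such that the arc of at least one contains the ends of the other. Define
\[W_q^\circ(\xi)=\sum_\pi(-1)^{|\pi|}q^{\nu(\pi)}X(\pi\xi),\qquad
\Theta_q\xi=\sum_{\pi:\ 0\text{ lies in every arc}}(-1)^{|\pi|}q^{\nu(\pi)}\pi\xi .\]
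For $q=0$ the polynomials $W_q^\circ(\xi)$ are essentially those of \cite{MiS}. Call $\xi$ \emph{cyclic} if it is invariant under rotation of the letters. By triangularity, the $W_q^\circ(\xi)$ with $\xi$ cyclic and $n\geq1$ span $\Pol$ modulo constants and commutators.

\begin{lem}\label{lem:cyclic}
Let $\xi\in\Hil^{\ot n}$ be cyclic, $n\geq1$. Then
\[\sum_ie_i\ot\big(\mathcal D_iW_q^\circ(\xi)\big)\Omega=n\,\Theta_q\xi .\]
Moreover $\dot\tau_q(W^\circ_q(\xi))$ vanishes for odd $n$, and for $n=2m$ it equals
\begin{equation}\label{eq:taudot}
(-1)^m\sum_{\sigma}\cross(\sigma)\,q^{m(m-1)-\cross(\sigma)-1}\,\sigma\xi,
\end{equation}
where $\sigma$ runs over complete pairings with at least one crossing.
\end{lem}
\begin{proof}
The cyclic derivative selects an unpaired letter. By cyclicity we may take it to be $0$, at the cost of the factor $n$. Split $\pi$ into the system $\pi'$ of the arcs containing $0$ and the rest, $\pi''$. An arc $B\in\pi''$ cannot contain an arc $A\in\pi'$. Hence the joint contribution of $A$ and $B$ to $\nu(\pi)$ is the number of ends of $B$ lying in $A$, just as if these ends were unpaired. Therefore $\nu(\pi)=\nu(\pi')+\iota(\pi'')+2\nest(\pi'')$, where $\pi''$ is viewed as a partial pairing of the letters other than $0$ left over by $\pi'$. Summing over $\pi''$ by \eqref{eq:wick} gives the first formula.

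Next, $\tau_s(W_q^\circ(\xi))$ is a sum over complete pairings $\sigma$ in which each pair has one of three states. It is either bare, if it comes from $\tau_s$, or it carries one of its two arcs and a sign $-1$. Two crossing pairs have weight $s$ if both are bare, and $q$ otherwise. Two non-crossing pairs have weight $q^2$ if one of them carries an arc containing the ends of the other, and $1$ otherwise. Differentiating at $s=q$ produces the factor $q^{\cross(\sigma)-1}$ and a choice of two crossing pairs $A,B$ which have to be bare.

We now sum over the states of the other pairs, one at a time. As $A$ and $B$ cross, every other pair has an arc which contains neither both ends of $A$ nor both ends of $B$. A minimal such arc, belonging to a pair $E$, contains no whole pair. The state of $E$ carrying this arc therefore cancels the bare state. The third state contributes $-q^{2j}$, where $j$ is the number of pairs not crossing $E$, whatever their states are. Delete $E$ and repeat. The total is $(-1)^{m-2}q^{m(m-1)-2\cross(\sigma)}$ for each choice of $A,B$, which gives \eqref{eq:taudot}.
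\end{proof}

The constant $27/4$ enters in the next statement. Here $v_{i,n}$ is the component of $v_i$ in $\Hil^{\ot n}$.

\begin{prop}\label{prop:velocity}
Let $0<c<27/4$. There are $q_0>0$ and $\vartheta<1$ such that for every $d$ there exist self-adjoint velocities $v(q)$ on the interval $I=\{q:|q|\leq q_0,\ q^2d\leq c\}$, with each $v_{i,n}(q)$ continuous in $q$ and $\sup_{q,i,n}\vartheta^{-n}\|v_{i,n}(q)\|_q<\infty$.
\end{prop}
\begin{proof}
Fix $\rho>1$ with $c\rho^4<27/4$. Let $\mathcal R$ be the completion of $\bigoplus_{n\geq1}\Hil^{\ot n}$ in the Hilbert norm $|\xi|^2=\sum_n\rho^{-2n}\|\xi_n\|_0^2$, and let $\mathcal R^\circ$ be the subspace of cyclic vectors. On $\mathcal R$ the contraction of one pair has norm $\rho^2\sqrt d$. Put $\gamma=q\rho^2\sqrt d$, so that $\gamma^2\leq c\rho^4$. Let $S$ be the contraction of the two neighbours of the letter $0$, divided by $\rho^2\sqrt d$; it is zero on words of length less than $3$.

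\emph{Step 1: $\Theta_q=1-\gamma S+O(q)$ on $\mathcal R$, uniformly in $d$.} Consider the systems of $k$ arcs, all containing $0$. Their ends divide the remaining letters among $1,\dots,n-1$ into gaps of sizes $g_0,\dots,g_{2k}$. A letter in the gap number $j$ lies in at least $|k-j|$ arcs, so $\nu(\pi)\geq k+\binom k2+\sum_j|k-j|g_j$. For given $n$ the size $g_k$ is determined by the other sizes, and there are at most $(2k)^k$ ways to pair the ends. This part of $\Theta_q$ therefore has norm at most $c_q^2(2k)^k|\gamma|^k|q|^{k(k-1)/2}$, and the sum of these bounds over $k\geq2$ is $O(q)$. For $k=1$ the term with $g_0=g_2=0$ is $-\gamma S$, and the others add up to $O(q)$. The same estimates show that $\Theta_q$ is norm continuous on $I$.

\emph{Step 2: $1-\gamma S$ is bounded below on $\mathcal R^\circ$, uniformly in $d$.} By \eqref{eq:count} we can fix $k$ with $8(c\rho^4)^k\leq\mathsf t_k$. If $d<\mathsf t_k$ and $q_0$ is small, then $|\gamma|\leq1/2$ and the claim is clear. Let $d\geq\mathsf t_k$ and $\xi\in\mathcal R^\circ$.

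For a tree $t$ with $k$ pairs, let $S_t$ be the adjoint of the isometry $e_j\ot\zeta\mapsto\rho^{2k}Y_{t,j}\ot\zeta$ of $\mathcal R$. Building $t$ one pair at a time, we get $S_t=S_{(p_1)}\cdots S_{(p_k)}$ with $0\leq p_j\leq2j-2$, where $S_{(p)}$ is the normalized contraction of the letters $p$ and $p+2$. For $p<n$ the tensor $\xi_n-\gamma S_{(p)}\xi_{n+2}$ is a rotation of $\xi_n-\gamma S\xi_{n+2}$, because $\xi$ is cyclic. Telescoping and using $|\gamma|<3$, we obtain
\[|\xi-\gamma^kS_t\xi|\leq3^k\,|\xi-\gamma S\xi|\qquad\text{for every such }t .\]
On the other hand $\|S_sS_t^*\|\leq1/d$ for $s\neq t$, so $\sum_t|S_t\xi|^2\leq(1+\mathsf t_k/d)|\xi|^2\leq2|\xi|^2$. Hence some $t$ satisfies $|\gamma^kS_t\xi|^2\leq2\gamma^{2k}\mathsf t_k^{-1}|\xi|^2\leq|\xi|^2/4$. It follows that $|\xi|\leq2\cdot3^k|\xi-\gamma S\xi|$.

\emph{Step 3.} For small $q_0$ the restriction $\Theta$ of $\Theta_q$ to $\mathcal R^\circ$ is thus bounded below for all $q\in I$. In \eqref{eq:taudot} the exponent of $q$ is at least $\binom m2-1$. Consequently $\phi_q(\xi)=\sum_nn^{-1}\dot\tau_q(W_q^\circ(\xi_n))$ is a bounded functional on $\mathcal R^\circ$, norm continuous in $q$. So is the functional $\psi_q=\phi_q(\Theta^*\Theta)^{-1}\Theta^*$ on $\mathcal R$, and $\psi_q\Theta=\phi_q$. Define $v_i$ by $\tau_q(v_i\zeta)=\psi_q(e_i\ot\zeta)$. By \eqref{eq:cut} we have $\|v_{i,n}\|_q\leq\|\psi_q\|\rho^{-n}(2-c_q)^{-n/2}$, which decays geometrically if $q_0$ is small. Lemma \ref{lem:cyclic} gives \eqref{eq:velocity}. Taking adjoints in \eqref{eq:velocity} shows that $v^*$ is a velocity too, and we replace $v$ by $(v+v^*)/2$.
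\end{proof}

\subsection*{Integrating the velocity}
We cannot expect $v$ to be a Lipschitz function of $X$ in the operator norm. We solve instead a linear equation on the Fock space, by the energy method for symmetric hyperbolic systems.

\begin{prop}\label{prop:flow}
In the situation of Proposition \ref{prop:velocity}, for every $q\in I$ there is a trace preserving isomorphism $\alg_0(d)\to\alg_q(d)$.
\end{prop}
\begin{proof}
In this proof constants may depend on $d$, but not on $q\in I$. Let $\mathcal S_q$ be the space of $x\in\F$ for which all the norms $\|x\|_{q,s}^2=\sum_n(1+n)^{2s}\|x_n\|_q^2$, $s=0,1,\dots$, are finite. By Bo\.zejko's inequality it is a dense $*$-subalgebra of $\alg_q(d)$, and its product $*_q$ is jointly continuous, uniformly in $q$. Let $\delta_q:\Pol\to\mathcal S_q$ be the derivation with $\delta_q(X_i)=v_i(q)$. Equation \eqref{eq:velocity} says that $\dot\tau_q=\tau_q\circ\delta_q$. For a $C^1$ curve $x(q)$ of tensors of bounded degree put
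\[\nabla x=\Big(\frac d{dq}+\delta_q\Big)(W_qx)\,\Omega=\dot x-Gx,\qquad\text{where }G=-W_q^{-1}\dot W_q-\delta_qW_q .\]
Then $\nabla$ satisfies the Leibniz rule for $*_q$, it commutes with the involution, and $\frac d{dq}\tau_q(x)=\tau_q(\nabla x)$. Hence
\begin{equation}\label{eq:metric}
\tfrac d{dq}\langle x,y\rangle_q=\langle\nabla x,y\rangle_q+\langle x,\nabla y\rangle_q .
\end{equation}
The blocks $G_{mn}:\F_n\to\F_m$ are continuous in $q$, since each involves only finitely many components of $v$. Applying \eqref{eq:metric} to constant curves gives $G_{mn}^*=-G_{nm}$ for $m\neq n$. We claim that for some $\vartheta_1<1$
\begin{equation}\label{eq:blocks}
\|G_{mn}\|\leq C\,(1+\min(m,n))\,\vartheta_1^{|m-n|}.
\end{equation}

By skew-symmetry we may assume that $m\geq n$. Then $W_q^{-1}\dot W_q$, which lowers the degree, does not contribute. Apply $\delta_q$ to \eqref{eq:wick}, and sum out the pairs not enclosing the differentiated letter, as in the proof of Lemma \ref{lem:cyclic}. This gives
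\[\delta_qW_qx=\sum_{p=1}^n\sum_{\pi}(-1)^{|\pi|}q^{\iota(\pi)+2\nest(\pi)}\,(\pi x)\#v .\]
Here all pairs of $\pi$ enclose the letter $p$, the tensor $\pi x$ is cut on both sides of that letter, and $(a\ot e_i\ot b)\#v=av_ib$. Suppose that $\pi$ has $j$ pairs, which together enclose $g$ unpaired letters besides $p$. There are at most $j!\,2^{g+2j}$ such $\pi$, and their weights are at most $|q|^{g+j(j+1)/2}$ in modulus. By \eqref{eq:cut} each of them has norm at most $C2^{g+2j}d^{j/2}$ as a map $\F_n\to\F\ot\Hil\ot\F$. The product of these three bounds is summable over $j$ and $g$.

Now expand $av_{i,n'}b$ by \eqref{eq:triple}. The output has degree $m=n-1-2j+n'-2(k+k'+l)$. Since $m\geq n$, we have $n'>m-n$ and $k,k',l\leq n'$, and also $h=n'-k-k'>2l$. As a map defined on the Hilbert space $\F\ot\F$, the term $q^{lh}\Phi_{k,k',l}(\cdot,v_{i,n'},\cdot)$ has norm at most $C|q|^{2l^2}d^{l/2}\|v_{i,n'}\|_q\leq C'\vartheta^{n'}$ in each bidegree; the factor $d^{l/2}$ is the cost of contracting $a$ with $b$. Thus $\|G_{mn}\|\leq Cn\sum_{n'>m-n}(1+n')^3\vartheta^{n'}$, which proves \eqref{eq:blocks}.

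Call a curve $x(q)\in\mathcal S_q$, $q\in I$, \emph{parallel} if $\sup_q\|x(q)\|_{q,s}<\infty$ for all $s$, and its components are $C^1$ and satisfy $\dot x_m=\sum_nG_{mn}x_n$. For such a curve \eqref{eq:metric} gives $\frac d{dq}\|x_m\|_q^2=2\re\sum_{n\neq m}\langle x_m,G_{mn}x_n\rangle_q$. By skew-symmetry and \eqref{eq:blocks},
\[\Big|\frac d{dq}\|x\|_{q,s}^2\Big|=\Big|\sum_{m\neq n}\big((1+m)^{2s}-(1+n)^{2s}\big)\re\langle x_m,G_{mn}x_n\rangle_q\Big|\leq C_s\|x\|_{q,s}^2,\]
with $C_0=0$. So a parallel curve has constant norm, and is determined by any one of its values. The same estimate holds for the finite-dimensional systems obtained by restricting to $m,n\leq K$. By Gronwall's lemma and the Arzel\`a-Ascoli theorem, their solutions subconverge as $K\to\infty$ to a parallel curve through any prescribed point of any $\mathcal S_q$.

If $x$ is parallel, its truncations satisfy $x_{\leq K}\to x$ and $\nabla x_{\leq K}\to0$ in every norm $\|\cdot\|_{q,s}$, uniformly in $q$. The Leibniz rule now shows that the product of two parallel curves is parallel. So are adjoints of parallel curves, and the constant curve $\Omega$. Thus $x(0)\mapsto x(q)$ is a unital $*$-isomorphism $\mathcal S_0\to\mathcal S_q$ which extends to a unitary between the Fock spaces. Conjugation by this unitary is the required isomorphism.
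\end{proof}

\section{A rigid tuple above the threshold}\label{sec:above}

In this section $\beta$ is a real number with $\beta^2>27/4$, and $(q,d)$ runs through a sequence such that $d\to\infty$ and $q\sqrt d\to\beta$. Constants do not depend on the term of the sequence, and $A\approx B$ means that $\|A-B\|\to0$. Define $\mu>0$ and $\chi$ by $\mu^{-2}=f(\beta^{-2})$ and $\beta\mu^2\chi=1$. From $f=1+xf^3$ and \eqref{eq:count} we get
\begin{equation}\label{eq:muchi}
\mu^2+\chi^2=1,\qquad 3\chi^2<1 .
\end{equation}
The coefficients $c_t=\mu\beta^{-|t|}$, indexed by trees, satisfy
\begin{equation}\label{eq:coeff}
c_\bullet=\mu,\qquad c_{N(t_1,t_2,t_3)}=\chi\,c_{t_1}c_{t_2}c_{t_3},\qquad c_{\bar t}=c_t,\qquad\sum_tc_t^2=1 .
\end{equation}

If $\cH$ is a Hilbert bimodule over $\alg_q(d)$, we equip $\cH^d$ with the scalar product $\frac1d\sum_j\langle\eta_j,\theta_j\rangle$. For tuples we write
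\[T(a,b,c)_j=d^{-1/2}\sum_ia_ib_jc_i,\qquad a\cdot b=\frac1d\sum_ia_ib_i .\]
For $\zeta\in\cH$ put $\lm_a\zeta=(a_j\zeta)_j$, $\rr_a\zeta=(\zeta a_j)_j$ and $\ad_a=\lm_a-\rr_a$. If $a$ is self-adjoint, then $\lm_a^*\eta=a\cdot\eta$ and $\rr_a^*\eta=\eta\cdot a$.

A tuple $a\in\F^d$ is \emph{equivariant} if the map $e_j\mapsto a_j$ commutes with the action of $O(d)$. Its entries then have only components of odd degree, and $\langle a_i,a_j\rangle=\delta_{ij}\|a\|^2$. Our approximate solution is the self-adjoint equivariant tuple
\[z=\sum_{t:\ \mathsf t_{|t|}\leq d}c_tY_t .\]
Its component of degree $2k+1$ has squared norm at most $2c_q^{2k+1}\beta^{-2k}\mathsf t_k$. Thus the components of $z$ decay exponentially, uniformly for large $d$. Moreover $\|z\|\to1$ and $\langle X,z\rangle=\mu$.

\subsection*{The linearization at $z$}
We treat two Hilbert spaces at once. The symbol $\V$ stands either for the space of equivariant tuples in $\F^d$, or for $(\F\ot\F)^d$, where $\F\ot\F$ is the coarse bimodule. In the first case $\lm_a$ and $\rr_a$ act on the $O(d)$-invariant vectors of $\F$. In the second case we view a vector of $\F\ot\F$ as a word with a \emph{wall} in it, and the rank one operators $|a\rangle\langle b|$ below are to be read as zero.

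\begin{lem}\label{lem:bound}
Let $a,b$ be homogeneous equivariant tuples of degrees at most $n$. Formula \eqref{eq:triple} writes each of the operators $T(a,b,\cdot)$, $T(a,\cdot,b)$, $T(\cdot,a,b)$ on $\V$ as a sum of at most $(1+n)^3$ terms. Each term shifts the degree by a fixed amount and has norm at most $C\|a\|\|b\|$. For fixed $n$, it changes by $O(q)\|a\|\|b\|$ if the maps $R$ are replaced by plain cutting and the bundles are contracted by the free scalar product.
\end{lem}
\begin{proof}
Let the three arguments be $u_1,u_2,u_3$, homogeneous and of norm $1$. Viewed as tensors, with the index as an additional factor, they have norm $\sqrt d$. We have to show that the tensor $q^{lh}\big(\sum_i\Phi_{k,k',l}(u_{1,i},u_{2,j},u_{3,i})\big)_j$ has norm $O(d)$. Contracting $u_1$ with $u_3$, and the result with $u_2$, gives the bound $C|q|^{lh}d^{3/2}$. This suffices if $lh\geq1$.

If $l=0$, the first contraction is $\sum_iu_{1,i}\ot u_{3,i}$. It has norm $\sqrt d$ rather than $d$, since at least one of $u_1,u_3$ is an orthonormal family. If $l>0$ and $h=0$, then $u_2$ is equivariant, as no strand passes over a wall. The second contraction then takes scalar products with the orthonormal family $(u_{2,j})_j$, and by Bessel's inequality it costs $C$ rather than $C\sqrt d$.

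Only the boundedness of the splitting maps and of the bilinear forms was used, so the last assertion follows from \eqref{eq:cut}.
\end{proof}

Put $V_1=N(\cdot,z,z)$, $V_2=N(z,\cdot,z)$ and $V_3=N(z,z,\cdot)$, as operators on $\V$. Two reductions apply to the next two lemmas. First, by Lemma \ref{lem:bound}, Bo\.zejko's inequality and the decay of $z$, all the operators in them are approximated, uniformly in $d$, by keeping only finitely many trees in $z$. We may therefore argue with fixed trees, and sum by \eqref{eq:coeff} at the end. Second, consider an operator which touches only the index and boundedly many letters at the two ends of a word. By \eqref{eq:cut}, its norm and its adjoint agree with those for the free scalar product up to a relative error $O(q)$. We may therefore compute with the free scalar product. We regard the index as one more letter, which in $Y_u$ is paired with the leg. A wall is counted as one or two letters, so as to make the length of the word odd.

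\begin{lem}\label{lem:relations}
For $a,b\in\{X,z\}$ and $k=1,2,3$ we have
\begin{enumerate}[{\normalfont(a)}]
\item $\lm_a^*\lm_b\approx\langle a,b\rangle\approx\rr_a^*\rr_b$ and $\lm_X^*V_k\approx0\approx\rr_X^*V_k$;
\item $V_k^*V_k\approx1$, \ $V_2^*V_1\approx\rr_z\lm_z^*$, \ $V_2^*V_3\approx\lm_z\rr_z^*$, \ $V_3^*V_1\approx|z\rangle\langle z|$;
\item $\lm_z\approx\mu\lm_X+\chi V_3\lm_z$ and $\rr_z\approx\mu\rr_X+\chi V_1\rr_z$.
\end{enumerate}
\end{lem}
\begin{proof}
Abbreviate $\lm_{Y_t}$ and $\rr_{Y_t}$ to $\lm_t$ and $\rr_t$. Contracting a non-empty suffix of a tree $t$ with a prefix of $\zeta$ contributes to $\lm_t$ an operator of norm $d^{-p/2}$, where $p$ is the number of letters of the suffix whose partner lies outside it. By Lemma \ref{lem:trees}(a), $p\geq1$. So $\lm_t$ may be replaced by the concatenation $\zeta\mapsto(Y_{t,j}\ot\zeta)_j$, and likewise $\rr_t$. Now (c) follows from \eqref{eq:coeff}.

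Each of the maps $\lm_t$, $\rr_t$, $N(\cdot,Y_s,Y_t)$, $N(Y_s,\cdot,Y_t)$, $N(Y_s,Y_t,\cdot)$ is then an isometry. In each degree, every tensor in its range carries the vector $\sum_ie_i\ot e_i$ at certain prescribed pairs of letters. Let $J,J'$ be two such maps. If they prescribe different partners for some letter, then $\|J'^*J\|\leq1/d$ in that degree. Otherwise the two prescriptions can be completed to a single diagram, and it remains to see when this happens.

For $\lm_s$ and $\lm_t$ it forces $s=t$, as the difference of the two prefixes is a closed interval of a tree. It never happens for $\lm_\bullet$ or $\rr_\bullet$ and a map of type $N$, since the leg of $N(u_1,u_2,u_3)$ is neither the first nor the last letter. This proves (a).

For two maps of type $N$ we obtain two decompositions of one diagram. By Lemma \ref{lem:trees} they can differ only by a closed interval passing between the two variable blocks. If the variable slots agree, the trees must agree. If $J=N(\cdot,Y_s,Y_t)$ and $J'=N(Y_{s'},\cdot,Y_{t'})$, then $t=t'$, the word has the form $s'\zeta st$, and $J'^*J=\rr_s\lm_{s'}^*$. If $J'=N(Y_{s'},Y_{t'},\cdot)$ instead, then $t'=s$, the diagram is the tree $N(s',s,t)$, there is no wall, and $J'^*J=|Y_t\rangle\langle Y_{s'}|$. Summing over trees and using the mirror symmetry we get (b).
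\end{proof}

\begin{lem}\label{lem:expansion}
On $\V$ we have
\begin{align*}
\chi\,T(\cdot,z,z)&\approx\chi(V_1+V_1^*)+\rr_X\rr_X^*+2\chi^2\,\rr_z\rr_z^*,\\
\chi\,T(z,\cdot,z)&\approx\chi(V_2+V_2^*)+|X\rangle\langle X|+2\chi^2\,|z\rangle\langle z|,\\
\chi\,T(z,z,\cdot)&\approx\chi(V_3+V_3^*)+\lm_X\lm_X^*+2\chi^2\,\lm_z\lm_z^* .
\end{align*}
\end{lem}
\begin{proof}
Fix trees $s,t$ in two of the slots, and a term of \eqref{eq:triple}, simplified as in Lemma \ref{lem:bound}. In each degree this term is a scalar multiple of a map which contracts some pairs of letters of the variable, creates some pairs, and carries the remaining letters through. The number of the latter is even. Hence the norm of the term, on all tuples of that degree, is attained at a diagram: take the pairs which are contracted, and pair the other letters arbitrarily. The image is then a multiple of a diagram. To decide whether the term is negligible it is therefore enough to estimate its matrix coefficients between diagrams.

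So we have four diagrams $u_1,\dots,u_4$ on a circle, $u_4$ being the output, joined by six bundles of parallel strands with $x=lh$ crossings. Add two external lines, one joining the legs of $u_1,u_3$ and one joining the legs of $u_2,u_4$. Strands, pairs and external lines form loops. If the loop $L$ contains $p_L$ pairs, the coefficient equals
\[q^x\,d^{-3/2}\prod_Ld^{\,1-p_L/2},\qquad\text{which has order }d^{\,e/2},\quad e=\sum_L(2-p_L)-x-3 .\]
A loop without external lines has $p_L\geq2$, because no strand returns to its own word. If both external lines lie on one loop, then $e<0$. Otherwise they lie on two \emph{special} loops, with $p$ pairs in total, and $e\leq1-x-p$. If $p=0$, then opposite legs are joined directly by strands, so $x\geq1$. Thus always $e\leq0$, and $e=0$ requires that $x+p=1$ and that every other loop has exactly two pairs. In that case each pair outside the special loops has both ends in the same bundle. A bundle not met by the special loops is then closed, so it is empty if one of its two words is a tree. There are two cases.

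\emph{Case $x=1$, $p=0$.} Each diagonal bundle is a single strand joining two legs, and the four side bundles are closed. Hence $s=t=\bullet$. The term is $q\sqrt d$ times $\rr_X\rr_X^*$, $|X\rangle\langle X|$ or $\lm_X\lm_X^*$, according as the variable is in the first, second or third slot. Its coefficient is $c_\bullet^2=\mu^2$, and $\chi\mu^2q\sqrt d\to1$.

\emph{Case $x=0$, $p=1$.} One special loop joins two opposite legs directly, so the other diagonal bundle is empty. The remaining two legs are joined to the ends of one pair. This pair lies in one of the first two words, which we call the \emph{root}. The three bundles at the root decompose it as $N(\cdot,\cdot,\cdot)$, and the two side bundles away from the root are closed.

If the root is the output, nothing is contracted, and these terms add up to $V_k$, where $k$ is the slot of the variable. If the root is the variable, both trees are entirely contracted with it, and these terms add up to $V_k^*$. If the root is one of the trees, the other tree is the mirror image of one of its three branches and is contracted with that branch. For instance, in $T(Y_s,Y_t,\cdot)$ we obtain
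\[\lm_{s_1}\lm_{\bar s_2}^*\quad\text{if }s=N(s_1,s_2,\bar t\,),\qquad\qquad\lm_{t_2}\lm_{\bar t_3}^*\quad\text{if }t=N(\bar s,t_2,t_3),\]
and in $T(Y_s,\cdot,Y_t)$ we obtain
\[|Y_{s_1}\rangle\langle Y_{\bar s_3}|\quad\text{if }s=N(s_1,\bar t,s_3),\qquad\quad|Y_{t_3}\rangle\langle Y_{\bar t_1}|\quad\text{if }t=N(t_1,\bar s,t_3).\]
By \eqref{eq:coeff} each of the first two families adds up to $\chi\lm_z\lm_z^*$, and each of the last two to $\chi|z\rangle\langle z|$. The first slot is symmetric to the third. Finally, in all the rank one terms a strand passes over the variable, so they do not occur in the presence of a wall.
\end{proof}

Apply the last formula of Lemma \ref{lem:expansion} to $z=\lm_z\Omega$. Lemma \ref{lem:relations} gives $\mu X+\chi V_3z\approx z$ and $V_3^*z\approx\chi z$. It also shows that multiplication by $z\cdot z$ on $\F\ot\F$, which is $\lm_z^*\lm_z$, is close to the identity. Therefore
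\begin{equation}\label{eq:approx}
\chi T(z,z,z)\approx(1+3\chi^2)z\ \text{ in }\F^d,\qquad z\cdot z\approx1\ \text{ in }\alg_q(d).
\end{equation}
The next lemma says that this approximate solution is stable. It uses the strict inequality in \eqref{eq:muchi}.

\begin{lem}\label{lem:stable}
Let $B_0=1+3\chi^2-\chi\big(T(\cdot,z,z)+T(z,\cdot,z)+T(z,z,\cdot)\big)$. There are $\Lambda,\kappa>0$ such that for large $d$, on both spaces $\V$,
\[B_0+2\Lambda(\lm_z\lm_z^*+\rr_z\rr_z^*)\geq\kappa .\]
\end{lem}
\begin{proof}
The operators $B_0$ are self-adjoint and uniformly bounded. Put $2\kappa=(1-3\chi^2)(1-\sqrt3|\chi|)^2$ and suppose that no $\Lambda$ works. Take an ultraproduct of the spaces $\V$ along a sequence of counterexamples with $\Lambda\to\infty$ and $d\to\infty$. There the relations of the last two lemmas hold exactly, and we obtain a unit vector $\eta\in\mathcal Q=\ker\lm_z^*\cap\ker\rr_z^*$ with $\langle\eta,B_0\eta\rangle\leq\kappa$.

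Note that $|a\rangle\langle a|\leq\lm_a\lm_a^*$, so $|z\rangle\langle z|$ vanishes on $\mathcal Q$. By Lemma \ref{lem:relations}(b) we have $V_j^*V_k=\delta_{jk}$ on $\mathcal Q$. By (a) and (c), $\lm_z^*V_k=\chi\lm_z^*V_3^*V_k$ and $\rr_z^*V_k=\chi\rr_z^*V_1^*V_k$, and these vanish on $\mathcal Q$. Thus the $V_k$ restrict to isometries of $\mathcal Q$ with orthogonal ranges. Decompose $\eta$ orthogonally as $\eta_0+\sum_kV_k\eta_k$, with $\eta_0,\dots,\eta_3\in\mathcal Q$. By (a),
\[\|\lm_X^*\eta\|=\|\lm_X^*\eta_0\|=\|\lm_{X-\mu z}^*\eta_0\|\leq(1-\mu^2)^{1/2}\|\eta_0\|=|\chi|\,\|\eta_0\|,\]
and the same holds for $\rr_X$. Lemma \ref{lem:expansion} now gives
\begin{align*}
\langle\eta,B_0\eta\rangle&\geq1+3\chi^2-2\chi\sum_{k=1}^3\re\langle\eta_k,\eta\rangle-3\chi^2\|\eta_0\|^2\\
&=\sum_{k=1}^3\|\eta_k-\chi\eta\|^2+(1-3\chi^2)\|\eta_0\|^2 .
\end{align*}
The vectors $(\eta_0,\eta_1,\eta_2,\eta_3)$ and $(0,\chi\eta,\chi\eta,\chi\eta)$ have norms $1$ and $\sqrt3|\chi|$. Hence the right-hand side is at least $2\kappa$, a contradiction.
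\end{proof}

\subsection*{The exact solution}
With $\Lambda$ as above, consider the $d$-tuple of noncommutative polynomials
\[F(y)=(1+3\chi^2)y-\chi T(y,y,y)+\Lambda(\lm_y+\rr_y)(y\cdot y-1).\]
Its formal derivative $F'(y)$ is a $d\times d$ matrix over $\alg_q(d)\ot\alg_q(d)^\op$, so it acts on $\cH^d$ for any bimodule $\cH$. The following is the goal of this section.

\begin{prop}\label{prop:rigid}
For large $d$ there is a self-adjoint tuple $y\in\alg_q(d)^d$ such that
\begin{enumerate}[{\normalfont(a)}]
\item $F(y)=0$;
\item $F'(y)+\Lambda\ad_y\ad_y^*$ is invertible on $(\F\ot\F)^d$;
\item $\ad_y$ is bounded below on $\F\ot\F$, and on $L^2(\Gamma_q(\br^{d'}))\ominus\bc\Omega$ for every $d'\geq d$.
\end{enumerate}
\end{prop}
\begin{proof}
Put $\widetilde F(y)=F(y)+\Lambda\ad_y\ad_z^*y$. This map preserves equivariance and self-adjointness. As $\ad_z^*z=0$, its derivative at $z$ is the self-adjoint operator
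\[B=F'(z)+\Lambda\ad_z\ad_z^*\approx B_0+2\Lambda(\lm_z\lm_z^*+\rr_z\rr_z^*),\]
where we used $z\cdot z\approx1$. So for large $d$ we have $B\geq\kappa/2$ on both spaces $\V$.

Let $w$ act on $\F_n$ as $w_n=(1+n/K)^5$, and let $\mathcal E$ be the Hilbert space of equivariant tuples with $\|a\|_w=\|wa\|<\infty$. By Lemma \ref{lem:bound}, Bo\.zejko's inequality and the decay of $z$, the part of $B$ which shifts the degree by $k$ has norm decaying exponentially in $|k|$, uniformly in $d$. Also $|w_{n+k}/w_n-1|\leq(1+|k|/K)^5-1$. We can thus fix $K$, independent of $d$, with $\|wBw^{-1}-B\|\leq\kappa/4$. Then $B$ is invertible on $\mathcal E$, and its inverse has norm at most $4/\kappa$.

We have $\sum_n(1+n)^3\|a^{(n)}\|\leq C\|a\|_w$, where $a^{(n)}$ is the component of degree $n$. In particular $\mathcal E\subset\alg_q(d)^d$, with $\max_j\|a_j\|\leq C\|a\|_w$. Moreover
\[\|T(a,b,c)\|_w\leq C\|a\|_w\|b\|_w\|c\|_w .\]
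To see this, group the homogeneous components according to the slot carrying the largest degree $n$. The output has degree at most $3n$, and $w_{3n}\leq3^5w_n$; now apply Lemma \ref{lem:bound} with that slot as the variable, and sum over the other two degrees. In the same way Bo\.zejko's inequality gives $\|w(xx')\|_q\leq C\|wx\|_q\|wx'\|_q$, which takes care of the remaining terms of $\widetilde F$. So $\widetilde F$ is a cubic polynomial map on $\mathcal E$ whose coefficients are bounded uniformly in $d$.

By \eqref{eq:approx} we have $\widetilde F(z)\to0$ in $\F^d$. The components of $\widetilde F(z)$ decay exponentially, uniformly in $d$, so also $\|\widetilde F(z)\|_w\to0$. For large $d$ the map $a\mapsto a-B^{-1}\widetilde F(a)$ is therefore a strict contraction of the ball of radius $8\kappa^{-1}\|\widetilde F(z)\|_w$ about $z$ in the self-adjoint part of $\mathcal E$. Its fixed point $y$ satisfies $\widetilde F(y)=0$ and $\|y-z\|_w\to0$.

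Expanding the commutators shows that $\sum_j[y_j,F(y)_j]=0$ identically, that is $\ad_y^*F(y)=0$. Hence $\|F(y)\|^2=\langle F(y),\widetilde F(y)\rangle=0$, which is (a). By Lemma \ref{lem:bound} the operator in (b) is $\approx B$, and (b) follows.

For (c), note that on the $q$-Fock space over $\bc^{d'}$ the operator $\zeta\mapsto\frac1d\sum_{i\leq d}X_i\zeta X_i$ equals $q^{\deg}+O(d^{-1/2})$, uniformly in $d'$ (as in \cite[Lemma 2.1]{DY}). Indeed, $q^{\deg}$ is the commutator of a left annihilation operator with the corresponding right creation operator. After this reordering every other term begins with a creation operator or ends with an annihilation operator, and a row of creation operators has norm at most $c_q^{1/2}$. On $\F\ot\F$ the same operator is $O(d^{-1/2})$, by \eqref{eq:RD}. Since $X\cdot X\approx1$, unit vectors $\zeta$ in the spaces in (c) satisfy $\|\ad_X\zeta\|\geq\sqrt2-o(1)$. On the other hand $(y-\mu X)\cdot(y-\mu X)\approx\chi^2$ in $\alg_q(d)$, by Lemma \ref{lem:relations}(a). Therefore $\|\ad_y\zeta\|\geq\sqrt2\mu-2|\chi|-o(1)$, and $\sqrt2\mu>2|\chi|$ by \eqref{eq:muchi}.
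\end{proof}

\section{Consequences for the isomorphism class of $q$-Gaussian algebras}\label{sec:main}

Let $\mlg=\Gamma_q(\br^{d'})$ and $\alg=\alg_q(d')$, with $2\leq d'<\infty$. Call a Hilbert $\alg$-bimodule \emph{tempered} if the two actions extend to a representation of $\alg\ot_{\min}\alg^\op$. Subbimodules, direct sums and ultraproducts of tempered bimodules are tempered. We need two known results.

\begin{tw}[{\cite[Section 4]{Shl}; see also \cite{KSW}}]\label{thm:AO}
The two actions of $\alg$ on $L^2(\mlg)$ induce a $*$-homomorphism from $\alg\ot_{\min}\alg^\op$ to the Calkin algebra of $L^2(\mlg)$.
\end{tw}

\begin{tw}[see \cite{Pop}]\label{thm:malleable}
Let $\nlg=L(\FG_n)\ot M_k(\bc)$, where $2\leq n\leq\infty$. There are a $\mathrm{II}_1$ factor $\widetilde\nlg\supset\nlg$, a pointwise $\|\cdot\|_2$-continuous group $(\alpha_t)_{t\in\br}$ of automorphisms of $\widetilde\nlg$, and an automorphism $\sigma$ of $\widetilde\nlg$, such that $\sigma|_\nlg=\mathrm{id}$ and $\sigma\alpha_t=\alpha_{-t}\sigma$. Moreover the $\nlg$-bimodule $L^2(\widetilde\nlg)\ominus L^2(\nlg)$ and the $\alpha_{\pi/2}(\nlg)$-$\nlg$-bimodule $L^2(\widetilde\nlg)$ are contained in multiples of the coarse bimodule.
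\end{tw}

Here one writes $L(\FG_n)=\Gamma_0(\mathsf K)$ and $\widetilde\nlg=\Gamma_0(\mathsf K\oplus\mathsf K)\ot M_k(\bc)$; the automorphisms come from the rotations of $\mathsf K\oplus\mathsf K$ and from the reflection $1\oplus-1$.

The next proposition is in the spirit of J.\,Peterson's $L^2$-rigidity \cite{Pet}. Its proof combines Popa's doubling argument with the rescaling of almost invariant vectors used in \cite{Sha} to produce harmonic cocycles. The difficulty is that $\alpha_t(y)-y$ is small only in $\|\cdot\|_2$, so the rescaled vectors may concentrate on projections of small trace. Step 1 deals with such vectors.

\begin{prop}\label{prop:obstruction}
Let $y\in\alg^d$ be self-adjoint, and let $F$ be a tuple of noncommutative polynomials with $F(y)=0$. Suppose that
\begin{enumerate}[{\normalfont(a)}]
\item $\ad_y$ is injective on $L^2(\mlg)\ominus\bc\Omega$ and on every tempered bimodule;
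\item if $\cH$ is tempered and $\eta\in\cH^d$ satisfies $F'(y)\eta=0$ and $\ad_y^*\eta=0$, then $\eta=0$.
\end{enumerate}
Then $\mlg$ is not isomorphic to $L(\FG_r)$ for any $r\in(1,\infty]$.
\end{prop}
\begin{proof}
Every $L(\FG_r)$ is an amplification of $L(\FG_2)$ or of $L(\FG_\infty)$. So suppose that $\mlg=p\nlg p$, with $\nlg$ as in Theorem \ref{thm:malleable}, and scale the trace $\tau$ of $\widetilde\nlg$ so that $\tau(p)=1$. Let $\cH_t=\alpha_t(p)L^2(\widetilde\nlg)p$, with $a\in\alg$ acting on the left by $\alpha_t(a)$ and on the right by $a$. The bimodules $\cH_0\ominus L^2(\mlg)$ and $\cH_{\pi/2}$ are tempered.

\emph{Step 1: if $t_k\to0$ and $\omega$ is a free ultrafilter, then the ultraproduct $\cH=\prod_\omega\cH_{t_k}$ is the direct sum of $L^2(\mlg)$, embedded as the classes of constant sequences, and a tempered bimodule.}

For the ultrapower $\cH_0^\omega$ this follows from Theorem \ref{thm:AO}, as compact operators annihilate weakly null sequences. In general, split the ultrapower of $L^2(\widetilde\nlg)$ into the closure $\mathcal L$ of the sequences bounded in operator norm and its complement $\mathcal L^\perp=\{(\zeta_k):\lim_\omega\|\zeta_k\|_1=0\}$. Both parts are invariant under multiplication by bounded sequences from $\widetilde\nlg$. On $\mathcal L$ the sequence $(\alpha_{t_k}(a))$ acts as $a$ does, so $\cH\cap\mathcal L=\cH_0^\omega\cap\mathcal L$ as bimodules. It remains to show that $\cH\cap\mathcal L^\perp$ is tempered.

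Let $\zeta=(\zeta_k)$ be a unit vector in $\cH\cap\mathcal L^\perp$. Then $\zeta'=(\alpha_{-t_k}(|\zeta_k^*|))$ and $\zeta''=(|\zeta_k|)$ are unit vectors in the tempered bimodule $\cH_0^\omega\cap\mathcal L^\perp$. For $\xi=u|\xi|\in L^2(\widetilde\nlg)$, the Cauchy-Schwarz inequality applied to $|\xi|^{1/2}u^*au|\xi|^{1/2}$ and $|\xi|^{1/2}b|\xi|^{1/2}$ reads
\[|\tau(\xi^*a\xi b)|^2\leq\tau(|\xi^*|a|\xi^*|a^*)\;\tau(|\xi|b|\xi|b^*).\]
Let $x\in\Pol\ot\Pol^\op$ have degree at most $n$ in each factor. Write its Schmidt decomposition $x=\sum_ls_l\,a_l\ot b_l^\op$, with $s_l\geq0$ and with orthonormal families $(a_l)$, $(b_l)$ of polynomials of degree at most $n$. Using the Cauchy-Schwarz inequality once more, and then \eqref{eq:RD}, we get
\[|\langle\zeta,x\zeta\rangle|\leq\Big\langle\zeta',\sum_ls_la_l\zeta'a_l^*\Big\rangle^{1/2}\Big\langle\zeta'',\sum_ls_lb_l\zeta''b_l^*\Big\rangle^{1/2}\leq C(1+n)^4\Big(\sum_ls_l^2\Big)^{1/2}.\]
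The last factor is $\|x\|_2\leq\|x\|_{\min}$. As in \cite{CHH}, we apply this to $(x^*x)^m$, take $2m$-th roots and let $m\to\infty$. It follows that $x$ acts on $\cH\cap\mathcal L^\perp$ with norm at most $\|x\|_{\min}$. This completes Step 1. By (a), the kernel of $\ad_y$ on $\cH$ is $\bc p$.

\emph{Step 2.} Put
\[\lambda(t)=\inf\{\|\ad_y\xi\|^2:\xi\in\cH_t,\ \|\xi\|_2=1\}.\]
Then $\lambda(t)\to0$ as $t\to0$. Also $\lambda(\pi/2)>0$, by (a) applied to an ultrapower of $\cH_{\pi/2}$. We record two tools.

First, if $\Xi$ is a self-adjoint $L^2$-operator and $g$ is $1$-Lipschitz, then $\|[Y,g(\Xi)]\|_2\leq\|[Y,\Xi]\|_2$ for bounded $Y$. This follows from the spectral theorem for left and right multiplication by $\Xi$. Apply it with $\Xi=\left(\begin{smallmatrix}0&\xi\\\xi^*&0\end{smallmatrix}\right)$ and $Y=\alpha_t(y_j)\oplus y_j$, where $\xi=u|\xi|\in\cH_t$. We obtain
\begin{equation}\label{eq:lip}
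\|\ad_y|\xi|\,\|\leq\sqrt2\,\|\ad_y\xi\|,\qquad\|\ad_y(u\min(|\xi|,1))\|\leq\|\ad_y\xi\|,
\end{equation}
where $|\xi|$ is viewed in $\cH_0$. Second, let $x\in\cH_t$ be a contraction and $\hat x=x\sigma(x)^*$. Then $\alpha_t(\hat x)\in\cH_{2t}$, and
\begin{equation}\label{eq:double}
\alpha_t(y_j)\hat x-\hat x\alpha_{-t}(y_j)=(\ad_yx)_j\,\sigma(x)^*-x\,\sigma((\ad_yx)_j)^* .
\end{equation}

Suppose that $\lambda(t)=0$, and take unit vectors $\xi_k=u_k|\xi_k|\in\cH_t$ with $\ad_y\xi_k\to0$. By \eqref{eq:lip} and Step 1 for $\cH_0^\omega$, we have $|\xi_k|\to p$ along $\omega$. Hence $\|u_k-\xi_k\|_2\to0$ and $u_k^*u_k\to p$. So $\|\hat u_k\|_2\to1$, and \eqref{eq:double} shows that $\lambda(2t)=0$. Since $\lambda(\pi/2)>0$, we conclude that $\lambda_k=\lambda(t_k)>0$ for $t_k=2^{-k}\pi$, $k\geq1$. As $\lambda_k\to0$, there is a free ultrafilter $\omega$ containing the set $\{k:\lambda(2t_k)\geq\lambda_k\}$. All limits below are taken along $\omega$.

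\emph{Step 3.} Choose unit vectors $\xi_k=u_k|\xi_k|\in\cH_{t_k}$ with $\|\ad_y\xi_k\|^2\leq(1+1/k)\lambda_k$. By Step 1 we may assume, after multiplying by a scalar, that $\xi_k\to p$. The element $x_k=u_k\min(|\xi_k|,1)$ is the contraction nearest to $\xi_k$, so $x_k\to p$ in $\|\cdot\|_2$ as well. By \eqref{eq:lip}, the tuples $\eta_k=\lambda_k^{-1/2}\ad_yx_k$ are bounded, and define $\eta\in\cH^d$.

The operators $\Delta_k=\ad_y^*\ad_y-\lambda_k$ on $\cH_{t_k}$ are positive and uniformly bounded, and $\langle x_k,\Delta_kx_k\rangle=o(\lambda_k)$. Hence $\|\Delta_kx_k\|_2=o(\lambda_k^{1/2})$, which gives $\ad_y^*\eta=0$. By the Leibniz rule, $F'(y)\ad_yx_k=\alpha_{t_k}(F(y))x_k-x_kF(y)=0$, so $F'(y)\eta=0$. By (b) the tempered component of $\eta$ vanishes. In other words, $\eta_k$ converges in norm to a tuple $\eta\in L^2(\mlg)^d$.

This tuple is self-adjoint. Indeed, in $\cH_0^d$ we have
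\[\lambda_k^{-1/2}\ad_y(x_k^*x_k)=x_k^*\eta_k-\eta_k^*x_k\longrightarrow\eta-\eta^*,\]
so $\eta-\eta^*$ lies in the closure of the range of $\ad_y$. It also lies in the kernel of $\ad_y^*$, because $\ad_y^*(\eta^*)=-(\ad_y^*\eta)^*=0$.

Finally apply \eqref{eq:double} to $x_k$. Since $\sigma$ fixes $\eta$, the right-hand side divided by $\lambda_k^{1/2}$ tends to $\eta_j-\eta_j^*=0$. Moreover $\hat x_k\to p$. Therefore $\lambda(2t_k)=o(\lambda_k)$, which contradicts the choice of $\omega$.
\end{proof}

\begin{proof}[Proof of the Theorem]
We may assume that $\varepsilon<1$. Part (i) follows from Propositions \ref{prop:velocity} and \ref{prop:flow} with $c=27/4-\varepsilon$.

Suppose that (ii) fails for every $q_0$, and put $c=27/4+\varepsilon$. Then there is a sequence of pairs $(q,d')$, with $q\to0$ of constant sign and $q^2d'\geq c$, for which $\Gamma_q(\br^{d'})$ is an interpolated free group factor. Let $d=\lceil c/q^2\rceil\leq d'$, so that $q\sqrt d\to\pm\sqrt c$. Far enough along the sequence, Proposition \ref{prop:rigid} provides a tuple $y$ in $\alg_q(d)\subset\alg_q(d')$ with $F(y)=0$. The algebra $\alg_q(d)\ot_{\min}\alg_q(d)^\op$ acts faithfully on $\F\ot\F$. Hence $\ad_y^*\ad_y$ is invertible in this algebra, and $F'(y)+\Lambda\ad_y\ad_y^*$ is invertible in the $d\times d$ matrices over it. They remain invertible in every tempered $\alg_q(d')$-bimodule. Together with Proposition \ref{prop:rigid}(c) this verifies the hypotheses of Proposition \ref{prop:obstruction}, and we reach a contradiction.
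\end{proof}

\begin{rem}
By \cite{MS}, the $q$-Gaussian variables have Lipschitz conjugate variables on both sides of the threshold. So this regularity, which suffices for factoriality and fullness, does not determine whether the algebra is a free group factor.
\end{rem}

The Theorem does not decide what happens in the window $q^2d=27/4+o(1)$. It also says nothing about values of $q$ which are not small; in particular the case of two generators and $q$ close to $1$ remains open. We expect the following picture, in which the Theorem would give $q(d)\sim\frac32\sqrt{3/d}$.

\begin{con}
For every $d\geq2$ there is $q(d)\in(0,1)$ such that $\Gamma_q(\br^d)$ is a free group factor for $0\leq q<q(d)$, and is not one for $q(d)<q<1$.
\end{con}

\end{document}
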